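\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Generic regularity of minimizing capillary hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minimizers of the capillary energy may be singular along the contact line. We prove that these singularities are not generic in the first two dimensions in which they can occur, for every contact angle and every smooth container. For nearly right angles, generic minimizers are smooth up to ambient dimension ten. In all dimensions, the bound on the dimension of the singular set generically improves by more than one.
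\end{abstract}

\maketitle

\section{Introduction}

Given a smooth compact Riemannian manifold with boundary $(X^{n+1},h)$, a smooth adhesion coefficient $\sigma\colon\partial X\to(-1,1)$, and a potential $g\in C^\infty(X)$, the equilibrium shapes of a liquid in the container $X$ are described by the Gauss energy
\begin{equation}\label{eq:energy}
\cA_g(E):=\cH^n(\partial^*E\setminus\partial X)-\int_{\partial^*E\cap\partial X}\sigma\,d\cH^n+\int_E g .
\end{equation}
If $E\subset X$ is a minimizer, its interface $M:=\overline{\partial^*E\setminus\partial X}$ has mean curvature $-g$ and meets the wall $\partial X$ at the angle $\theta=\arccos\sigma$, wherever it is smooth.

\subsection*{Singularities on the contact line}
Geometric applications of \eqref{eq:energy}, for instance to scalar curvature comparison \cite{Li}, need the following property:

\smallskip\noindent
{\bf (R)} {\it The interface $M$ is a smooth hypersurface with boundary $M\cap\partial X$, transversal to $\partial X$.}

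\smallskip
Denote by $\Sing E$ the set of points of $M$ near which {\bf (R)} fails. For a constant $\sigma$, let $k_*(\sigma)$ be the least $n$ for which a half-space of $\R^{n+1}$ contains a non-flat minimizing cone, and set $k:=\min_{x\in\partial X}k_*(\sigma(x))$. The theory of De Philippis and Maggi \cite{DPM}, together with dimension reduction, gives
\begin{equation}\label{eq:classical}
\dim(\Sing E\cap\partial X)\le n-k,\qquad \dim(\Sing E\setminus\partial X)\le n-7 .
\end{equation}
Here $\dim$ is the Hausdorff dimension, and a negative bound means that the set is empty. Chodosh, Edelen, and Li \cite[Theorem 1.2]{CEL} proved that $k_*\ge4$ always, and that $k_*\ge7$ for $\sigma$ close to $0$. Their Theorem 1.4, combined with the classification of one-phase cones in the recent preprint \cite{OAI}, gives $k_*\ge 7$ also for $|\sigma|$ close to $1$. On the other hand, Firester, Tsiamis, and Wang \cite{FTW} constructed singular minimizing capillary cones with $n=7$, for suitable angles.

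It is then natural to ask whether singularities on the contact line survive a small perturbation of the data. Interior singularities of area-minimizing hypersurfaces do not, in ambient dimension $8$ \cite{HS,Sm}, $9$ and $10$ \cite{CMS1,CMS2}, and $11$ \cite{CMSW}. Similar results hold for the one-phase Bernoulli problem \cite{FY1,FY2} and for nonlocal minimal surfaces \cite{DFV}. For capillary hypersurfaces we know of no result of this kind, apart from the case of a right angle on a flat wall, where one can reflect.

We give a positive answer to the generic regularity problem for every contact angle, in the first two singular dimensions. It is enough to add a constant to the potential, that is, to change the pressure. For $n\ge7$ set
\[
\alpha_n:=\tfrac{n-2}2-\sqrt{\tfrac{(n-2)^2}4-(n-1)}\in(1,2].
\]
Our main result is as follows (Theorem~\ref{teo:family} contains a more precise, local statement).

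\begin{teo}\label{teo:main}
There is $\alpha>0$, depending only on $n$ and $\max|\sigma|$, such that for a.e.\ $t\in\R$ the energy $\cA_{g-t}$ has a unique minimizer $E_t$, and
\[
\dim(\Sing E_t\cap\partial X)\le n-k-1-\alpha .
\]
If $n\ge7$, then in addition $\dim(\Sing E_t\setminus\partial X)\le n-8-\alpha_n$, and one can take $\alpha>1$ provided $\max|\sigma|$ is small, depending only on $n$.

In particular, there is an absolute constant $\sigma_0>0$ with the following property. Assume that
\begin{equation}\label{eq:range}
n\le\min\{k+1,9\},\qquad\text{or}\qquad n\le9\ \text{ and }\ \max|\sigma|\le\sigma_0 .
\end{equation}
Then $E_t$ satisfies {\bf (R)} for a.e.\ $t$, and the potentials all of whose minimizers satisfy {\bf (R)} form an open and dense subset of $C^\infty(X)$.
\end{teo}

\begin{oss}
With the bounds on $k_*$ recalled above, {\bf (R)} holds in the following ambient dimensions. Only the second row uses \cite{OAI}.
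\[
\begin{array}{l|c|c}
 &\text{every minimizer}&\text{generic minimizers}\\ \hline
\text{any contact angle}& n+1\le4& n+1\le6\\
\theta\text{ close to }0\text{ or }\pi& n+1\le7& n+1\le9\\
\theta\text{ close to }\pi/2& n+1\le7& n+1\le10
\end{array}
\]
Theorem~\ref{teo:main} does not give generic smoothness in all dimensions, and it does not address minimizers under a volume constraint.
\end{oss}

\subsection*{Capillary minimal hypersurfaces}
One can also keep the energy fixed and perturb only the boundary datum. Let $\HH:=\{x=(x_0,x')\in\R\times\R^n: x_0>0\}$. By the \emph{flat energy} we mean \eqref{eq:energy} in $\overline\HH$, with the Euclidean metric, constant $\sigma$, and $g=0$.

\begin{teo}\label{teo:plateau}
Let $\sigma$ be constant, and assume \eqref{eq:range} with $k=k_*(\sigma)$. Let $E$ be a local minimizer of the flat energy in $B_2\cap\overline\HH$. Then, in $B_1\cap\overline\HH$, the set $E$ is the limit of a decreasing sequence of local minimizers of the same energy that have no singular points.
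\end{teo}

\subsection{Comments on the proofs and structure of the paper}
Minimizers for different pressures are nested. A scalar parameter is used in a similar way to produce monotone families of equilibrium measures in \cite{KM,CF}. For monotone families we use the scheme of \cite{FRS,CMS2}: we show that singular points of different interfaces are far apart compared to the difference of the parameters, and that the union of all the singular sets obeys the same dimension bound as each of them. As in \cite{Sim,Wa,CMS1,FY2}, the first property comes from the growth of positive Jacobi fields towards the vertex of a cone.

In the interior theory this scheme rests on two facts: the regular part of a minimizing cone is connected \cite{BG}, and nested minimizing cones coincide. We do not know either fact for capillary cones; a boundary version of the Harnack inequality of \cite{BG} is asked for in \cite[Remark 4.6]{CEL}. Our argument avoids them as follows.
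\begin{itemize}
\item A balancing identity for the contact line shows that \emph{every} component of the regular part of a singular cone is curved (Lemma~\ref{lem:components}).
\item We measure the separation of two interfaces by a low quantile of their distance. This quantity ignores a neighborhood of the singular set and detects the component on which the interfaces are closest (Proposition~\ref{prop:step}).
\item We descend from the macroscopic scale, and show that two interfaces which start close stay close along some component for as long as both are almost conical (Lemma~\ref{lem:trap}).
\end{itemize}

In Section~\ref{sec:families} we state the result for monotone families. Sections~\ref{sec:proof1} and~\ref{sec:proof2} deduce Theorems~\ref{teo:main} and~\ref{teo:plateau} from it. The analysis of singularities is carried out in the appendices: Appendix~\ref{app:known} collects the known theory, Appendix~\ref{app:cones} studies minimizing cones, and Appendix~\ref{app:generic} proves the result for monotone families.

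\section{From minimizers to monotone families}\label{sec:families}

From now on $n\ge4$, since otherwise there are no singular points. In this section $X$ need not be compact. A set $E$ is a \emph{local minimizer} if it minimizes \eqref{eq:energy} with respect to modifications in compact subsets of $X$, which are allowed to meet $\partial X$. We write $\Reg E:=M\setminus\Sing E$, and $\nu$ for the outer unit normal. A \emph{component} of $E$ is a connected component $N$ of $\Reg E$. It is a manifold with boundary $\partial N=N\cap\partial X$, and $N^\circ:=N\setminus\partial X$ is connected. Sets converge in the $L^1_{\rm loc}$ sense.

\begin{defn}[Monotone family]\label{defn:family}
Let $T$ be a compact interval. A family $\{E_t\}_{t\in T}$, with interfaces $M_t$, is \emph{strictly monotone} if:
\begin{itemize}
\item[\textit{i)}] $E_t$ is a local minimizer of $\cA_{g-p(t)}$, where $p\colon T\to\R$ is nondecreasing;
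\item[\textit{ii)}] $E_t\subset E_s$ for $t<s$;
\item[\textit{iii)}] for every continuity point $t$ of the family and every compact $K\subset\Reg E_t\setminus\partial X$, there is $c>0$ such that $\dist(K,M_s)\ge c|s-t|$ for all $s$ close to $t$.
\end{itemize}
\end{defn}

Here $t$ is a continuity point if $E_s\to E_t$ as $s\to t$. By \textit{ii)}, this excludes only countably many $t$.

\begin{teo}\label{teo:family}
For every $n$ there is a lower semicontinuous function $\alpha_*\colon(-1,1)\to(0,\infty)$, with $\alpha_*(0)\ge\alpha_n$ if $n\ge7$, such that the following holds. Let $\{E_t\}_{t\in T}$ be strictly monotone, and assume that $k_*(\sigma)\ge k$ and $\alpha_*(\sigma)\ge\alpha>0$ on $\partial X$. Then
\begin{gather*}
\dim\{t\in T:\Sing E_t\cap\partial X\ne\emptyset\}\le\frac{n-k}{1+\alpha},\\
\dim(\Sing E_t\cap\partial X)\le n-k-1-\alpha\quad\text{for a.e. }t\in T .
\end{gather*}
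If $n\ge7$, the same bounds hold for $\Sing E_t\setminus\partial X$, with $7$ and $\alpha_n$ in place of $k$ and $\alpha$.
\end{teo}

The function $\alpha_*$ is defined in \eqref{eq:alpha}, and the theorem is proved in Appendix~\ref{app:generic}. Monotone families arise from the following standard comparison argument.

\begin{oss}\label{rmk:comparison}
Let $\phi\ge0$ and $t\le s$. Let $E$ and $F$ minimize $\cA_{g-t\phi}$ and $\cA_{g-s\phi}$ in a class of sets which is closed under unions and intersections. Compare $E$ with $E\cap F$ and $F$ with $E\cup F$. Since
\[
\cA_g(E\cap F)+\cA_g(E\cup F)\le\cA_g(E)+\cA_g(F),
\]
we get $(s-t)\int_{E\setminus F}\phi=0$, and both comparisons are equalities. Thus $E\cap F$ minimizes $\cA_{g-t\phi}$ and $E\cup F$ minimizes $\cA_{g-s\phi}$.
\end{oss}

\section{Proof of Theorem~\ref{teo:main}}\label{sec:proof1}

Since $|\sigma|<1$, the energy is lower semicontinuous and minimizers exist (see \cite[Chapter 19]{Ma}). For each $t$ we choose a minimizer $E_t$ of $\cA_{g-t}$. The proof has three steps.

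\smallskip\noindent\textbf{Step 1: Monotonicity and uniqueness.}
By Remark~\ref{rmk:comparison} with $\phi\equiv1$, if $t<s$ then every minimizer of $\cA_{g-t}$ is contained in every minimizer of $\cA_{g-s}$. Hence, for all but countably many $t$, all minimizers of $\cA_{g-t}$ have the same volume. They then coincide, because the union and the intersection of two minimizers are minimizers. Property \textit{iii)} follows from Lemma~\ref{lem:linear}(a), applied to the finitely many components that meet $K$. So $\{E_t\}$ is strictly monotone on every compact interval, with $p(t)=t$.

\smallskip\noindent\textbf{Step 2: Dimension bounds and density.}
Let $\alpha$ be the minimum of $\alpha_*$ on $[-\max|\sigma|,\max|\sigma|]$. By lower semicontinuity $\alpha>0$, and $\alpha>1$ if $n\ge7$ and $\max|\sigma|$ is small. Theorem~\ref{teo:family} gives the two dimension bounds.

Choose $\sigma_0$ so that $|\sigma|\le\sigma_0$ implies $k_*(\sigma)\ge7$, as well as $\alpha_*(\sigma)>1$ for $n=7,8,9$. Under \eqref{eq:range} both bounds are negative, so {\bf (R)} holds for a.e.\ $t$. Letting $t\to0$ along such values proves density.

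\smallskip\noindent\textbf{Step 3: Openness.}
Let $g_j\to g$ in $C^\infty(X)$, and let $F_j$ be a minimizer of $\cA_{g_j}$ with a singular point $x_j$. Along a subsequence, $F_j$ converges to a minimizer $F$ of $\cA_g$, and $x_j\to x$. By Theorem~\ref{teo:known}(b,c), $x\in\Sing F$. Hence the set of potentials with a singular minimizer is closed. \qed

\section{Proof of Theorem~\ref{teo:plateau}}\label{sec:proof2}

In this section all balls are intersected with $\overline\HH$. We first note that minimal components cannot be closed up.

\begin{oss}\label{rmk:noncompact}
Let $N$ be a component of a local minimizer in $B_R$, for the Euclidean metric and constant $\sigma$. If $N$ has zero mean curvature, then it is not relatively compact in $B_R$. Otherwise we could apply the divergence theorem on $N$, using the cutoffs of Remark~\ref{rmk:cutoff}. The field $x_0e_0$ vanishes on $\partial N$, so $\int_N|\nabla x_0|^2=0$. As $|\nabla x_0|=\sin\theta$ on $\partial N$, this gives $\partial N=\emptyset$. The field $x$ then gives $\cH^n(N)=0$, which is absurd.
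\end{oss}

\begin{proof}[Proof of Theorem~\ref{teo:plateau}]
Fix a smooth function $\phi$ which vanishes on $\overline{B_1}$ and is positive elsewhere. For $t\in[0,1]$ we minimize $\cA_{-t\phi}$, computed in $B_{7/4}$, among the sets that agree with $E$ outside $B_{3/2}$. Let $E_t$ be a minimizer of maximal volume. By Remark~\ref{rmk:comparison}, it contains all other minimizers, and $E\subset E_t\subset E_s$ for $t<s$.

\smallskip\noindent\textbf{Step 1: $E_t\to E$ as $t\downarrow0$.}
The limit $F\supset E$ is a minimizer for $t=0$. It has the same energy as $E$, so it is a local minimizer of the flat energy in $B_2$. By Remark~\ref{rmk:noncompact}, every component of $E$ or of $F$ meets $B_2\setminus\overline{B_{3/2}}$, where the two sets agree. By Lemma~\ref{lem:touch}, they agree near $\Reg E\cup\Reg F$. Thus $\chi_F-\chi_E$ has zero distributional gradient, and $F=E$.

\smallskip\noindent\textbf{Step 2: The family is strictly monotone in $B_1$.}
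Properties \textit{i)} and \textit{ii)} hold with $g=0$ and $p\equiv0$. By Remark~\ref{rmk:noncompact}, every component of $E_t$ in $B_{3/2}$ meets $\{\phi>0\}$. So Lemma~\ref{lem:linear}(a), applied in $B_{3/2}$, gives \textit{iii)}.

By Theorem~\ref{teo:family} and \eqref{eq:range}, $E_t$ has no singular points in $B_1$ for a.e.\ $t$. We conclude by letting $t\downarrow0$ along such values.
\end{proof}

\appendix

\section{Results from the Regularity Theory}\label{app:known}

We work in a chart, so that $X$ is a relatively open subset of $\overline\HH$. A vector is \emph{horizontal} if it is tangent to $\partial\HH$. Given $E$ and a point $x$, we set $E^{x,r}:=(E-x)/r$. If $E$ is a local minimizer, then so is $E^{x,r}$, for the data $h(x+r\,\cdot)$, $\sigma(x+r\,\cdot)$, and $rg(x+r\,\cdot)$.

\begin{teo}\label{teo:known}
Local minimizers have the following properties.
\begin{itemize}
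\item[(a)] For $x\in M$ and $r$ small, $cr^n\le\cH^n(M\cap B_r(x))\le Cr^n$, with locally uniform constants. The set $\Sing E$ is closed and satisfies \eqref{eq:classical}. In particular $\dim\Sing E\le n-4$.
\item[(b)] Let $E_j$ be local minimizers for data that converge smoothly to $(h,\sigma,g)$, with $|\sigma|<1$. Then a subsequence converges to a local minimizer $E$. Moreover $M_j\to M$ locally in the Hausdorff sense, and the area measures of $M_j$ converge weakly to that of $M$.
\item[(c)] In the situation of {\rm(b)}, every point of $\Reg E$ has a neighborhood in which, for $j$ large, $M_j$ is a single smooth graph converging smoothly to $M$, up to the wall.
\item[(d)] If $x\in M$ and $r_j\to0$, every limit of $E^{x,r_j}$ is a cone. After a linear change of variables making $h(x)$ Euclidean, this cone minimizes the flat energy with coefficient $\sigma(x)$ if $x\in\partial X$, and it minimizes perimeter in $\R^{n+1}$ otherwise.
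\end{itemize}
\end{teo}

Away from the wall this is classical \cite{Ma}. At the wall, the density estimates, compactness, and $\eps$-regularity are proved in \cite{DPM}, and Schauder theory upgrades the convergence in (c). Item (d) and the dimension bound follow from the monotonicity formula \cite{KT,DEGL}; see \cite[Section 1]{CEL}.

We call a minimizing cone \emph{singular} if its vertex is a singular point. By (c), tangent cones at singular points are singular, and so are limits of singular cones.

\begin{oss}\label{rmk:cutoff}
Since $\cH^{n-2}(\Sing E)=0$, the upper area bound and the usual covering argument provide Lipschitz functions $0\le\chi_j\le1$ that vanish near $\Sing E$, converge to $1$ pointwise on $\Reg E$, and satisfy $\int_M|\nabla\chi_j|^2\to0$ on compact sets. The same holds on the link of a minimizing cone.
\end{oss}

Let $N$ be a component of a local minimizer of the flat energy. Denote by $A$ its second fundamental form and by $\xi$ the outer conormal of $\partial N$. We consider the problem
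\begin{equation}\label{eq:jacobi}
\begin{cases}
\Delta w+|A|^2w=-\kappa&\text{in }N,\\
\partial_\xi w=qw&\text{on }\partial N,
\end{cases}
\end{equation}
where $\kappa\ge0$ is a constant and $q=\cot\theta\,A(\xi,\xi)$, with the sign conventions of \cite{RS,CEL}. This is the linearization of the Euler--Lagrange system: $w$ is the normal speed of a variation that preserves the contact angle and increases the mean curvature at rate $\kappa$. In particular, $\nu\cdot e$ solves \eqref{eq:jacobi} with $\kappa=0$ for every horizontal vector $e$.

We use the weak and the full Harnack inequality for linear elliptic equations with smooth coefficients, both in the interior and under a homogeneous oblique boundary condition \cite{Lie}. Let $w\ge0$ solve \eqref{eq:jacobi}, and let $K\subset N$ be compact. A barrier in a small interior ball, followed by the weak Harnack inequality along a chain of balls, gives $\kappa\le C\inf_Kw$. Therefore
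\begin{equation}\label{eq:harnack}
\sup_Kw\le C(N,K)\inf_Kw .
\end{equation}

\begin{lem}[Linearization]\label{lem:linear}
Let $E_j$ and $F_j$ be nested local minimizers, with the same metric and adhesion coefficient, and with smoothly converging data. Assume that the potential of the larger set is that of the smaller set minus $\eps_j\phi$, where $0\le\eps_j\to0$ and $\phi\ge0$ is smooth. Suppose that $E_j\to E$, $F_j\to F$, and $E=F$ near a component $N$ of $E$. Let $d_j$ be the distance from the interface of $F_j$, evaluated on the interface of $E_j$, and regarded as a function on $N^\circ$ through the graph parametrization. Let $K\subset N^\circ$ be compact.
\begin{itemize}
\item[(a)] If $\phi\not\equiv0$ on $N$, there is $c>0$ such that $d_j\ge c\,\eps_j$ on $K$ for $j$ large.
\item[(b)] Assume that $\phi\equiv1$, that the limit energy is flat, and that $m_j:=\max_Kd_j>0$. Then a subsequence of $d_j/m_j$ converges, locally uniformly in $N^\circ$, to a nonnegative solution of \eqref{eq:jacobi} on $N$.
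\end{itemize}
\end{lem}

\begin{proof}
Near a point of $N$, write both interfaces as graphs in a direction $e$ with $\nu\cdot e>0$. If the point lies on the wall we take $e$ horizontal, so that the graphs are defined on the same half-ball. Let $z_j\ge0$ be the difference of the two graphs.

Subtract the Euler--Lagrange systems. We find that $z_j$ solves a linear uniformly elliptic equation, whose right-hand side is $-\eps_j$ times a positive smooth factor times the value of $\phi$ on one of the graphs. It also satisfies a homogeneous oblique boundary condition. By Theorem~\ref{teo:known}(c), the coefficients converge smoothly to those of the linearized system at $N$. On compact subsets of $N^\circ$ we have $d_j=(\nu\cdot e+o(1))z_j$.

In case (a), a barrier gives $z_j\ge c\,\eps_j$ in a small interior ball where $\phi>0$. Since $z_j$ is a nonnegative supersolution in every chart, the weak Harnack inequality propagates this bound to $K$.

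In case (b), part (a) gives $\eps_j\le Cm_j$. By the Harnack inequality and the connectedness of $N$, the functions $z_j/m_j$ are bounded in each chart, up to the wall. By Schauder estimates a subsequence converges smoothly. The limits, multiplied by $\nu\cdot e$, agree on overlapping charts and solve \eqref{eq:jacobi} with $\kappa=\lim\eps_j/m_j$.
\end{proof}

\section{Jacobi Fields on Minimizing Capillary Cones}\label{app:cones}

Let $C\subset\HH$ be a singular cone minimizing the flat energy, with interface $M$. Each component $N$ of $C$ is the cone over a connected minimal hypersurface $L:=N\cap\partial B_1$ of the hemisphere. In general $L$ is not compact.

\subsection{Components of a singular cone}

\begin{lem}\label{lem:components}
There is $a=c(n)\sin^n\theta>0$ such that every component $N$ of a singular minimizing cone satisfies
\[
\cH^n(N\cap B_1)\ge2a,\qquad\partial N\ne\emptyset,\qquad A\not\equiv0\ \text{ on }N .
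\]
In particular, the number of components is at most a constant $m$, locally uniform in $\sigma$.
\end{lem}

\begin{proof}
\textbf{Step 1: The area bound.}
On $\partial N$ we have $e_0\cdot\xi=-\sin\theta$. For $f\ge0$ with compact support in $N$, the divergence theorem applied to $fe_0$ gives $\sin\theta\int_{\partial N}f\le\int_N|\nabla f|$. We combine this with the Michael--Simon inequality \cite{MS} for minimal hypersurfaces with boundary:
\[
\|f\|_{L^{n/(n-1)}(N)}\le C(n)\Big(\int_N|\nabla f|+\int_{\partial N}f\Big)\le\frac{2C(n)}{\sin\theta}\int_N|\nabla f| .
\]
By Remark~\ref{rmk:cutoff} we can take $f=(1-|x|)_+$. Since $N$ is a cone, the number $v:=\cH^n(N\cap B_1)>0$ then satisfies $v^{(n-1)/n}\le C'(n)v/\sin\theta$. This is the desired bound.

\smallskip\noindent\textbf{Step 2: The contact line is balanced.}
Linear functions satisfy $\Delta_Lf=-(n-1)f$ on $L$. Let $f=x\cdot e$ with $e$ horizontal, and let $\chi_j$ be the cutoffs on the link. We integrate over $L$ the divergences of $\chi_j\nabla x_0$ and of $\chi_j(f\nabla x_0-x_0\nabla f)$. On $\partial L$ we have $x_0=0$ and $\partial_\xi x_0=-\sin\theta$. Letting $j\to\infty$, we obtain first that $\partial L$ has finite measure, and then
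\begin{equation}\label{eq:balance}
\sin\theta\,\cH^{n-2}(\partial L)=(n-1)\int_Lx_0>0,\qquad\int_{\partial L}x\cdot e=0 .
\end{equation}
In particular $\partial N\neq\emptyset$.

\smallskip\noindent\textbf{Step 3: No component is flat.}
Suppose that $A\equiv0$ on $N$. Since $\partial N\ne\emptyset$, $N$ lies in a closed half-hyperplane $P$ transversal to the wall, with edge $\{x_0=0,\ x\cdot e=0\}$ for some horizontal $e\neq0$. The set $P\setminus\Sing C$ is connected, and $N$ is open and closed in it. Hence $N=P\setminus\Sing C$.

Any other component $N'$ is then disjoint from $P$, so it lies in one of the two connected components of $\overline\HH\setminus P$. Thus $x\cdot e$ has a strict sign on $\partial N'$, which contradicts \eqref{eq:balance} for $N'$. So $N$ is the only component, and $M=P$. This is impossible because $C$ is singular.
\end{proof}

\begin{lem}\label{lem:touch}
Let $E$ and $F$ be nested local minimizers of the same flat energy, and let $N$ be a component of $E$. If the interface of $F$ meets $N^\circ$, then $E=F$ in a neighborhood of $N$ in $\overline\HH$.
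\end{lem}

\begin{proof}
At a common point in $N^\circ$, any tangent cone to $F$ contains, or is contained in, a half-space. Since it minimizes perimeter, it is that half-space. Thus $F$ is regular at this point, and $E=F$ nearby by the strong maximum principle. As $N^\circ$ is connected, $E=F$ near $N^\circ$.

Let $z\in\partial N$. The interface of a tangent cone to $F$ at $z$ contains the half-hyperplane tangent to $N$. By analyticity, this cone has a component on which $A\equiv0$, so by Lemma~\ref{lem:components} it is not singular. Hence $z\in\Reg F$. Near $z$ the interface of $F$ is a single graph which contains $N$, so $E=F$ there.
\end{proof}

\subsection{The principal eigenvalue}
For Lipschitz functions $\varphi$ with compact support in $L$, not necessarily zero on $\partial L$, set
\[
Q(\varphi):=\int_L\big(|\nabla\varphi|^2-|A|^2\varphi^2\big)-\int_{\partial L}q\varphi^2,\qquad
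\mu(N):=-\inf\Big\{Q(\varphi):\int_L\varphi^2=1\Big\}.
\]
Let $\mu_*(\sigma)$ be the infimum of $\mu(N)$ over all components of all singular minimizing cones with coefficient $\sigma$. If there are none, $\mu_*(\sigma)=+\infty$. We define
\begin{equation}\label{eq:alpha}
\alpha_*(\sigma):=\max\Big\{\alpha\le\tfrac{n-2}2:\ \alpha(n-2-\alpha)\le\mu_*(\sigma)\Big\}.
\end{equation}

\begin{oss}[Cones without a wall]\label{rmk:interior}
A singular cone minimizing perimeter in $\R^{n+1}$ has a single component $N$ \cite{BG}. It has $\cH^n(N\cap B_1)\ge c(n)$, and $\mu(N)\ge n-1$ by a theorem of Zhu \cite{Zhu}. For these cones we regard all vectors as horizontal, we drop the boundary conditions, and we replace $k_*$ and $\alpha_*$ by $7$ and $\alpha_n$. With these conventions, Lemmas~\ref{lem:linear} and~\ref{lem:touch}, Proposition~\ref{prop:growth}, and Corollary~\ref{cor:spine} hold with the same proofs.
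\end{oss}

The properties of $\alpha_*$ stated in Theorem~\ref{teo:family} follow from the next lemma.

\begin{lem}\label{lem:eigenvalue}
The function $\mu_*$ is positive and lower semicontinuous, and $\mu_*(0)\ge n-1$.
\end{lem}

\begin{proof}
\textbf{Step 1: $\mu(N)>0$ for every component.}
Let $\nu'=(\nu_1,\dots,\nu_n)$ be the horizontal part of $\nu$. Each $\nu_i$ is a $0$-homogeneous solution of \eqref{eq:jacobi} with $\kappa=0$, so $Q(\chi_j\nu_i)=\int_L\nu_i^2|\nabla\chi_j|^2\to0$. Moreover
\[
Q(\chi_j|\nu'|)=\sum_{i=1}^nQ(\chi_j\nu_i)-\int_L\chi_j^2\big(|\nabla\nu'|^2-\big|\nabla|\nu'|\big|^2\big).
\]
The last integrand is nonnegative. Unless it vanishes a.e., $Q(\chi_j|\nu'|)<0$ for $j$ large.

Suppose it vanishes. Near a point of $\partial N$ we have $\nu'\ne0$, so $\nu'/|\nu'|$ is constant there. Then the Gauss map has rank at most one near this point. Since $A$ is trace-free, it vanishes there. By analyticity $A\equiv0$ on $N$, contradicting Lemma~\ref{lem:components}.

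\smallskip\noindent\textbf{Step 2: Semicontinuity.}
Let $\sigma_j\to\sigma$, and let $N^j$ be a component of a singular minimizing cone $C_j$ with coefficient $\sigma_j$. Along a subsequence, $C_j$ converges to a singular cone $C$, with components $N_1,\dots,N_l$. Fix a normalized test function $\varphi_i$ on the link of each $N_i$. Choose connected compact sets $K_i\subset N_i$ that contain a neighborhood of $\supp\varphi_i$ and satisfy $\cH^n(M\cap B_1\setminus\bigcup_iK_i)<a$.

For $j$ large, the interface of $C_j$ contains a connected smooth graph over each $K_i$, and the rest of it has area less than $a$ in $B_1$. By Lemma~\ref{lem:components}, $N^j$ meets one of these graphs, and hence contains it. Transplanting $\varphi_i$ and then optimizing over the $\varphi_i$, we find
\[
\liminf_j\mu(N^j)\ge\min_i\mu(N_i).
\]
The right-hand side is at least $\mu_*(\sigma)$, which proves semicontinuity. It is also positive by Step 1. Taking $\sigma_j=\sigma$ and a minimizing sequence $N^j$, we get $\mu_*(\sigma)>0$.

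\smallskip\noindent\textbf{Step 3: The right angle.}
If $\sigma=0$, the even reflection of $C$ is a singular cone minimizing perimeter in $\R^{n+1}$, and its regular part is the double of $\Reg C$. By Remark~\ref{rmk:interior}, $\Reg C$ is connected. Since $q=0$, a test function on the doubled link restricts, on one of the two halves, to a test function whose Rayleigh quotient is not larger. Thus $\mu(\Reg C)\ge n-1$.
\end{proof}

\subsection{Growth of positive solutions}

\begin{prop}\label{prop:growth}
Let $N$ be a component of a singular minimizing cone, let $0<\gamma<\alpha_*(\sigma)$, and let $K\subset N$ be compact. There is $c>0$ such that every nonnegative solution $w$ of \eqref{eq:jacobi} satisfies
\[
\inf_{\rho K}w\ge c\,\rho^{-\gamma}\sup_Kw\qquad\text{for all }\rho\in(0,1).
\]
\end{prop}

\begin{proof}
By \eqref{eq:harnack} we may assume $w>0$. Choose $\varphi$ with $\int_L\varphi^2=1$ and $-Q(\varphi)\ge\gamma(n-2-\gamma)$. For $u\in\R$ and $y\in L$, set $v(u,y):=\log w(e^uy)$. Then $\partial_\xi v=q$ on $\partial L$, and
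\[
v_{uu}+v_u^2+(n-2)v_u+\Delta_Lv+|\nabla_Lv|^2+|A|^2\le0 .
\]
An integration by parts gives
\[
\int_L\varphi^2\big(\Delta_Lv+|\nabla_Lv|^2+|A|^2\big)=\int_L|\varphi\nabla_Lv-\nabla\varphi|^2-Q(\varphi)\ge\gamma(n-2-\gamma).
\]
Set $b(u):=\int_L\varphi^2v(u,\cdot)$ and $f:=b'+\gamma$. By Jensen's inequality $\int_L\varphi^2v_u^2\ge(b')^2$, so
\[
f'\le-f\,(f+n-2-2\gamma)\qquad\text{on }\R .
\]
Suppose $f(u_0)>0$. Since $2\gamma<n-2$, on $(-\infty,u_0]$ we then have $f>0$ and $(1/f)'\ge1$, which is impossible. Hence $b'\le-\gamma$, and therefore
\[
\sup_{\rho\supp\varphi}w\ge e^{b(\log\rho)}\ge\rho^{-\gamma}e^{b(0)}\ge\rho^{-\gamma}\inf_{\supp\varphi}w .
\]
We conclude by applying \eqref{eq:harnack} on $K\cup\supp\varphi$ to $w$ and to $w(\rho\,\cdot)$.
\end{proof}

\begin{cor}\label{cor:spine}
Let $N$ be a component of a singular minimizing cone $C$, and let $V(N)$ be the space of horizontal vectors $y$ such that $\nu\cdot y\equiv0$ on $N$. Then $\dim V(N)\le n-k_*(\sigma)$. Moreover, if $y$ is horizontal and $\nu\cdot y$ does not change sign on $N$, then $y\in V(N)$.
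\end{cor}

\begin{proof}
The function $\nu\cdot y$ is a bounded solution of \eqref{eq:jacobi}, so the second claim follows from Proposition~\ref{prop:growth}.

Let $y\in V(N)$. If $z\in N^\circ$ does not belong to $\Sing C+\R y$, the whole line $z+\R y$ lies in $N$. Such points are dense in $N$, because $\dim(\Sing C+\R y)\le n-3$. So $\overline N+y=\overline N$, and $\overline N$ is a cone with vertex $y$. If $y$ were a regular point of $C$, then $N$ would be flat, contradicting Lemma~\ref{lem:components}. Thus $V(N)\subset\Sing C$, and \eqref{eq:classical} gives the first claim.
\end{proof}

\section{Generic Regularity for Monotone Families}\label{app:generic}

We prove Theorem~\ref{teo:family}. We write the argument for points of the wall. For interior points it is identical, with the conventions of Remark~\ref{rmk:interior}.

By a countable covering we may work in one chart, on which $|\sigma|$ stays away from $1$. Let $m$ be the corresponding constant from Lemma~\ref{lem:components}. We may assume $n\ge k$, and discard the countably many discontinuity points of the family. Set
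\[
\cS:=\{(x,t):\ x\in\Sing E_t\cap\partial X,\ t\text{ is a continuity point}\},
\]
and fix $\gamma\in(0,\alpha)$. Given $\eps>0$ and $r_0\in(0,1]$, we say that $(y,s)\in\cS$ is \emph{$(\eps,r_0)$-conical} if the half-ball of radius $r_0$ centered at $y$ lies in the chart, and
\[
\big|\big(E_s^{y,r}\,\triangle\,E_s^{y,r'}\big)\cap B_1\big|\le\eps\qquad\text{whenever }0<r/2\le r'\le r\le r_0 .
\]

\begin{oss}\label{rmk:conical}
By Theorem~\ref{teo:known}(b,d), for every $\eps>0$ each point of $\cS$ is $(\eps,r_0)$-conical for some $r_0$. Conversely, suppose that $(y_j,s_j)$ is $(\eps_j,r_{0,j})$-conical, with $\eps_j\to0$ and $r_j/r_{0,j}\to0$. Then every limit of $E_{s_j}^{y_j,r_j}$ is invariant under dilations with factor in $[1,2]$, so it is a cone.
\end{oss}

\subsection{Separation near a singular point}
In this subsection $(x,t)\in\cS$ is fixed, and all constants may depend on it. After an affine change of variables, $x=0$ and $h(0)$ is Euclidean. This does not affect Remark~\ref{rmk:conical}, which is all that we use about conical points. Distances and areas are now Euclidean.

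Let $a$ be the constant of Lemma~\ref{lem:components} for $\sigma(0)$. For $s\in T$, we define the \emph{separation at scale $r$} by
\[
\omega_s(r):=\inf\Big\{\ell\ge0:\ \cH^n\big(M_t\cap B_r\cap\{\dist(\cdot,M_s)\le\ell r\}\big)\ge ar^n\Big\}.
\]
For $r$ small we have $\cH^n(M_t\cap B_r)>ar^n$, by Lemma~\ref{lem:components} applied to the tangent cones. For each such $r$ there is $c(r)>0$ such that
\begin{equation}\label{eq:start}
\lim_{s\to t}\omega_s(r)=0,\qquad\omega_s(r)\ge c(r)|s-t|\quad\text{for $s$ close to $t$}.
\end{equation}
The limit holds because $M_s\to M_t$. For the lower bound, choose a compact set $K\subset\Reg E_t\setminus\partial X$ with $\cH^n(M_t\cap B_r\setminus K)<ar^n$. Then $r\,\omega_s(r)\ge\dist(K,M_s)$, and Definition~\ref{defn:family}\,\textit{iii)} applies.

\begin{prop}\label{prop:step}
There is $\eta>0$ such that the following holds. If $r\le\eta$, $s\in T$, and $\omega_s(r)\le\eta$, then
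\[
\omega_s(\rho r)\ge\rho^{-1-\gamma}\omega_s(r)\qquad\text{for some }\rho\in[\eta,1/2].
\]
\end{prop}

\begin{proof}
Otherwise there are $r_j\to0$ and $s_j\in T$ such that $\delta_j:=\omega_{s_j}(r_j)\to0$ and
\begin{equation}\label{eq:contra}
\omega_{s_j}(\rho r_j)<\rho^{-1-\gamma}\delta_j\qquad\text{for all }\rho\in[1/j,1/2].
\end{equation}
In particular $\delta_j>0$. Along a subsequence, $s_j-t$ has a fixed sign, $E_t/r_j$ converges to a singular cone $C$ with interface $M$, and $E_{s_j}/r_j$ converges to a local minimizer $F$ of the same flat energy. The sets $C$ and $F$ are nested.

Let $N_1,\dots,N_l$ be the components of $C$. Choose compact sets $K_i\subset N_i^\circ\cap B_1$ with
\begin{equation}\label{eq:leftover}
\cH^n\Big(M\cap B_1\setminus\bigcup_iK_i\Big)<a .
\end{equation}
By Lemma~\ref{lem:components}, $\cH^n(K_i)>a$ for every $i$. We apply Proposition~\ref{prop:growth} with an exponent between $\gamma$ and $\alpha$, and fix $\rho\le1/2$ so small that
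\begin{equation}\label{eq:rho}
\inf_{\rho K_i}w\ge2\rho^{-\gamma}\sup_{K_i}w
\end{equation}
for every $i$ and every nonnegative solution $w$ of \eqref{eq:jacobi} on $N_i$.

For $j$ large, $M_t/r_j$ is a graph over $K_i\cup\rho K_i$. Let $d_j$ be the distance from $M_{s_j}/r_j$, evaluated on this graph. The graph over $K_i$ has area greater than $a$, so the definition of $\delta_j$ gives
\[
\max_{K_i}d_j\ge\delta_j\qquad\text{for every }i .
\]
By \eqref{eq:contra}, the part of $(M_t/r_j)\cap B_\rho$ within distance $\rho^{-\gamma}\delta_j$ from $M_{s_j}/r_j$ has area at least $a\rho^n$. By \eqref{eq:leftover} and the convergence of the area measures, it meets the graph over some $\rho K_i$. Along a subsequence $i$ is fixed, and
\[
\min_{\rho K_i}d_j\le\rho^{-\gamma}\delta_j\to0 .
\]
Hence the interface of $F$ meets $N_i^\circ$, and Lemma~\ref{lem:touch} shows that $F=C$ near $N_i$.

We can now apply Lemma~\ref{lem:linear}(b), with $K=K_i$ and $\eps_j=r_j|p(s_j)-p(t)|$. The functions $d_j/\max_{K_i}d_j$ converge to a nonnegative solution $w$ of \eqref{eq:jacobi} on $N_i$. It satisfies $\sup_{K_i}w=1$ and $\inf_{\rho K_i}w\le\rho^{-\gamma}$, contradicting \eqref{eq:rho}.
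\end{proof}

We decrease $\eta$ so that \eqref{eq:start} holds for all $r\le\eta$. For two cones with the same vertex, the separation does not depend on the scale. Proposition~\ref{prop:step} then forces it to be either zero or at least $\eta$. The next lemma is a quantitative form of this gap.

\begin{lem}\label{lem:trap}
For every $\delta\in(0,\eta]$ there is $\eps_\delta\in(0,\eta)$ such that the following holds. Let $(y,s)\in\cS$ be $(\eps_\delta,r_0)$-conical, and assume that $\omega_s(r_1)\le\eta$ for some $r_1\le\eps_\delta r_0$. Then
\[
\omega_s(r)\le\delta\qquad\text{for all $r>0$ with }|y|/\eps_\delta\le r\le r_1 .
\]
\end{lem}

\begin{proof}
By iteration over dyadic scales, it suffices to prove the following for $\eps$ small: if $(y,s)$ is $(\eps,r_0)$-conical, $|y|/\eps\le r\le\eps r_0$, and $\omega_s(r)\le\eta$, then $\omega_s\le\delta$ on $[r/2,r]$.

Suppose this fails for a sequence $\eps_j\to0$, with points $(y_j,s_j)$ and scales $r_j$. Along a subsequence, $E_t/r_j\to C$ and $E_{s_j}/r_j\to C'$. Since $y_j/r_j\to0$, Remark~\ref{rmk:conical} shows that $C'$ is a cone, and its interface $M'$ contains $0$. Hence $d:=\dist(\cdot,M')$ is $1$-homogeneous. Set
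\[
G(\ell):=\cH^n(M\cap B_1\cap\{d\le\ell\}),\qquad\omega_\infty:=\inf\{\ell\ge0:G(\ell)\ge a\}.
\]
By homogeneity, $G$ is strictly increasing until it reaches the value $\cH^n(M\cap B_1)\ge2a$. Thus, for every $\rho>0$,
\begin{align*}
\cH^n(M\cap\overline{B_\rho}\cap\{d\le\ell\rho\})&<a\rho^n\quad\text{if }\ell<\omega_\infty,\\
\cH^n(M\cap B_\rho\cap\{d<\ell\rho\})&>a\rho^n\quad\text{if }\ell>\omega_\infty .
\end{align*}
The distance functions converge locally uniformly and the area measures converge weakly. It follows that
\begin{equation}\label{eq:quantile}
\omega_{s_j}(\rho_jr_j)\to\omega_\infty\qquad\text{whenever }\rho_j\to\rho\in(0,1].
\end{equation}
Proposition~\ref{prop:step} provides $\rho_j\in[\eta,1/2]$ with $\omega_{s_j}(\rho_jr_j)\ge2\,\omega_{s_j}(r_j)$. So $\omega_\infty\ge2\omega_\infty$, that is, $\omega_\infty=0$. Now \eqref{eq:quantile} shows that $\omega_{s_j}\to0$ uniformly on $[r_j/2,r_j]$, a contradiction.
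\end{proof}

\begin{prop}\label{prop:local}
For every $(x,t)\in\cS$ and $\zeta>0$ there is $\eps>0$ with the following property. For every $r_0\in(0,1]$ there are $\tau\in(0,1)$ and $\Lambda<\infty$ such that the set $\mathcal Y$ of all $(\eps,r_0)$-conical points $(y,s)\in\cS$ with $|s-t|\le\tau$ satisfies:
\begin{itemize}
\item[(a)] $|s-t|\le\Lambda|y-x|^{1+\gamma}$ for all $(y,s)\in\mathcal Y$;
\item[(b)] for each $r\le\tau$ there is a union $Z$ of at most $m$ linear subspaces of dimension at most $n-k$, such that $\dist(y-x,Z)\le\zeta r$ for all $(y,s)\in\mathcal Y$ with $|y-x|\le r$.
\end{itemize}
\end{prop}

\begin{proof}
Since $\zeta$ is arbitrary, the statement does not depend on the choice of norm, and we keep the coordinates above. Both conclusions persist when $\eps$ and $\tau$ decrease, so we can prove them separately.

\smallskip\noindent\textbf{Step 1: Proof of (a).}
Let $\eps:=\eps_\eta$ and $r_1:=\eps r_0$. By \eqref{eq:start}, for $\tau$ small,
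\[
c|s-t|\le\omega_s(r_1)\le\eta\qquad\text{if }|s-t|\le\tau .
\]
Let $(y,s)\in\mathcal Y$. If $|y|>\eps r_1$, then (a) holds with $\Lambda=(\eps r_1)^{-1-\gamma}$. Otherwise, Lemma~\ref{lem:trap} gives $\omega_s(r)\le\eta$ for $|y|/\eps\le r\le r_1$. We apply Proposition~\ref{prop:step} repeatedly, starting from $r_1$. This produces scales $r_{i+1}\in[\eta r_i,r_i/2]$ such that
\[
\omega_s(r_1)\le(r_i/r_1)^{1+\gamma}\omega_s(r_i)\le\eta\,(r_i/r_1)^{1+\gamma}\qquad\text{as long as }r_i\ge|y|/\eps .
\]
If $y=0$, the process never stops, and $s=t$. If $y\ne0$, the last such scale satisfies $r_i\le|y|/(\eps\eta)$. In both cases (a) follows.

\smallskip\noindent\textbf{Step 2: Proof of (b).}
Suppose that for each $\eps=1/j$ there is $r_{0,j}$ for which (b) fails for every $\tau$. By \eqref{eq:start}, for $j$ large we can choose $\tau_j\le r_{0,j}/j^2$ such that $\omega_s(r_{0,j}/j)\le\eta$ whenever $|s-t|\le\tau_j$. Let $r_j\le\tau_j$ be a scale at which (b) fails.

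Along a subsequence, $E_t/r_j$ converges to a singular cone $C$ with interface $M$. Let $Z$ be the union of the spaces $V(N)$ over the components $N$ of $C$. By Lemma~\ref{lem:components} and Corollary~\ref{cor:spine}, this is an admissible choice in (b). Hence there are $(1/j,r_{0,j})$-conical points $(y_j,s_j)$ with
\[
|s_j-t|\le\tau_j,\qquad|y_j|\le r_j,\qquad\dist(y_j/r_j,Z)>\zeta .
\]
Along a further subsequence, $y_j/r_j$ converges to a horizontal vector $y\notin Z$. By Remark~\ref{rmk:conical}, $E_{s_j}/r_j\to y+C'$, where $C'$ is a minimizing cone with interface $M'$. We may assume that $s_j\ge t$ for all $j$; in the opposite case the inclusions below are reversed. Then $C\subset y+C'$, and by scaling
\begin{equation}\label{eq:nested}
C\subset\lambda y+C'\quad\text{for all }\lambda>0,\qquad C\subset C' .
\end{equation}

Fix $\delta\in(0,\eta]$ and $R\ge1/\eps_\delta$. For $j$ large, Lemma~\ref{lem:trap} applies with $r_1=r_{0,j}/j$, and gives $\omega_{s_j}(Rr_j)\le\delta$. We pass to the limit and rescale by $R$. Since $|y|\le1$, we obtain
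\[
\cH^n\big(M\cap B_1\cap\{\dist(\cdot,M')\le\delta+1/R\}\big)\ge a .
\]
Letting $R\to\infty$ and $\delta\to0$ gives $\cH^n(M\cap M')>0$. So $M'$ meets $N^\circ$ for some component $N$ of $C$, and $C'=C$ near $N$ by Lemma~\ref{lem:touch}.

For $z\in N^\circ$ and $\lambda$ small, \eqref{eq:nested} now gives $z-\lambda y\in\overline C$. Hence $\nu\cdot y\ge0$ on $N$ (in the opposite case, $\nu\cdot y\le0$). By Corollary~\ref{cor:spine}, $y\in V(N)\subset Z$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{teo:family}}
It remains to run a covering argument of the type used in \cite{FRS,CMS2}.

Fix $\beta>n-k$, and let $Z$ be as in Proposition~\ref{prop:local}(b). A subset of $\overline{B_r}$ that lies within distance $\zeta r$ from $Z$ can be covered by $C(n)\,m\,\zeta^{-(n-k)}$ closed balls of radius $4\zeta r$, centered in that subset. We fix $\zeta<1/8$ so small that this number is at most $(4\zeta)^{-\beta}$.

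We split $\cS$ into countably many pieces, in four rounds.
\begin{itemize}
\item We fix $i\in\mathbb N$ such that the constant $\eps$ of Proposition~\ref{prop:local} is at least $1/i$ at all points of the piece.
\item We fix $r_0$ such that all points of the piece are $(1/i,r_0)$-conical. This is possible by Remark~\ref{rmk:conical}.
\item We fix $\tau$ and $\Lambda$ for which Proposition~\ref{prop:local} holds, with this $r_0$, at all points of the piece.
\item We arrange that the piece has diameter at most $\tau$.
\end{itemize}
Let $\cS'$ be one of the resulting pieces. For every $(x,t)\in\cS'$, the set $\mathcal Y$ of Proposition~\ref{prop:local} contains all of $\cS'$.

Set $r_l:=(4\zeta)^l\tau$. By (b) and induction, the projection of $\cS'$ to $X$ is covered by at most $Cr_l^{-\beta}$ balls of radius $r_l$, centered in this projection. By (a), the parameters $t$ that correspond to any one of these balls lie in an interval of length $2\Lambda r_l^{1+\gamma}$. Hence the projection of $\cS'$ to $T$ has dimension at most $\beta/(1+\gamma)$.

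Let $n_l(t)$ be the number of these intervals that contain $t$. Then $\int n_l(t)\,dt\le Cr_l^{1+\gamma-\beta}$. So, for every $b>\beta-1-\gamma$,
\[
\sum_lr_l^{\,b}\,n_l(t)<\infty\qquad\text{for a.e. }t .
\]
The slice $\{x:(x,t)\in\cS'\}$ is covered by $n_l(t)$ balls of radius $r_l$. For a.e.\ $t$, it is therefore $\cH^b$-null if $b>0$, and empty if $b\le0$.

We take the union over the countably many pieces, and let $\beta\downarrow n-k$ and $\gamma\uparrow\alpha$ along sequences. This gives both bounds. \qed

\end{document}
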